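\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, linkcolor=black, citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{conv}{Convention}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\epsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fL}{\mathfrak{L}}

\title[Invariant measures of plane polynomial automorphisms]{Invariant measures for groups of plane polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

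\begin{abstract}
We prove that a probability measure on $\C^2$ which is invariant under a non-elementary group of polynomial automorphisms has finite support. No assumption is made on entropy or on Lyapunov exponents. It follows that stationary measures of non-elementary, non-dissipative random walks are finitely supported, which answers a question of Nerri\`ere, and that two loxodromic automorphisms with the same measure of maximal entropy have a common iterate, as conjectured by Dujardin.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be the group of polynomial automorphisms of $\C^2$. An element of $G$ is \textbf{loxodromic} if it is conjugate to a product of H\'enon maps. A subgroup is \textbf{non-elementary} if two of its loxodromic elements generate a free group of rank two, and \textbf{purely loxodromic} if all its non-trivial elements are loxodromic. A finitely supported probability measure $\mu$ on $G$ inherits these adjectives from the group generated by its support. For a sequence $\omega=(f_n)_{n\geq 0}$ of independent elements of law $\mu$, we write $f^n_\omega=f_{n-1}\cdots f_0$.

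\begin{conv}
Invariant and stationary measures on $\C^2$ are Borel probability measures. We set $\Omega=dx\wedge dy$.
\end{conv}

\subsection{Invariant and stationary measures}
A single H\'enon map preserves uncountably many ergodic measures. Our main result is that only finite orbits survive when a second, independent automorphism is added.

\begin{thm}\label{thmA}
Every measure on $\C^2$ which is invariant under a non-elementary subgroup of $G$ is finitely supported.
\end{thm}

A measure $\nu$ is \textbf{$\mu$-stationary} if $\sum\mu(f)f_*\nu=\nu$, and $\mu$ is \textbf{non-dissipative} if $\sum\mu(f)\log|\mathrm{Jac}(f)|\geq 0$. When $\mu$ is non-elementary, non-dissipative and purely loxodromic, Nerri\`ere \cite{N} proved that stationary measures are compactly supported and invariant. His classification leaves three possible kinds of non-atomic ergodic measures: absolutely continuous ones, those with real stable and unstable conditionals, and those which are not hyperbolic. He asked whether a non-elementary, non-dissipative $\mu$ can have a non-atomic stationary measure \cite[Question 1.4]{N}. The answer is negative.

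\begin{thm}\label{thmB}
Let $\mu$ be a finitely supported, non-elementary and non-dissipative probability measure on $G$. Every $\mu$-stationary measure on $\C^2$ is invariant and finitely supported.
\end{thm}

Finite orbits do occur, and the conclusion fails for some dissipative walks \cite{N}. By a theorem of Lamy \cite{La}, two loxodromic elements without a common iterate generate a non-elementary group. Hence Theorem \ref{thmA} has the following consequence.

\begin{cor}\label{corC}
If two loxodromic automorphisms $f$ and $g$ preserve a common measure with infinite support, then $f^n=g^m$ for some non-zero integers $n$ and $m$. This holds in particular if they have the same measure of maximal entropy.
\end{cor}

\subsection{Elements close to the identity}
The main difficulty comes from measures with zero Lyapunov exponents, for which there are no stable manifolds to work with. The substitute is a field of real subspaces along which the group acts like a flow.

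\begin{thm}\label{thmD}
Let $\Gamma\subset G$ be a purely loxodromic free group of rank two whose elements have Jacobian $1$. There is a $\Gamma$-invariant field of real subspaces $P(z)\subset\C^2$, of lower semicontinuous dimension, with the following properties.
\begin{enumerate}
\item Let $X$ be a closed invariant set and $U$ an open subset of $X$ on which $\dim P$ is constant. Then $P$ is continuous on $U$, and every continuous section of $P$ has, through each point of $U$, an integral curve contained in $X$.
\item The field $P$ does not vanish identically on any non-empty perfect compact invariant set.
\end{enumerate}
\end{thm}

\subsection{Ingredients of the proofs}
Let $K$ be the set of points with bounded orbit. It is polynomially convex, so that $\check H^2(K,\C)=0$. The aim is to show that a non-atomic invariant measure lives on a totally real surface which is open in $K$ and has countable boundary. Such a surface would give a non-zero class in $\check H^2(K,\C)$.

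If all measures on a perfect invariant set were hyperbolic, Roda's theorem \cite{Ro} and uniform expansion would produce a closed surface on which $\Omega$ is positive, against Stokes' formula. So zero exponents must occur, and they force the group to contain elements close to the identity on small balls. Up to exponentially small errors, these elements are time-one maps of vector fields, and $P$ is spanned by deep brackets of these fields.

Two points require new arguments. First, the brackets might be too small to be seen. We show that commutators would then approach the identity at the speed of a tower of exponentials, which their degrees forbid. Second, the fields might disappear at finer scales. We exclude this by combining the Nullstellensatz with the bound on the derived length of solvable Lie algebras of vector fields. It then remains to determine the dimension of $P$ and its isotropy. Dimensions $3$ and $4$ lead to a rotation domain, which we rule out by changing the absolute value of the ground field.

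\subsection{Related results}
Measure rigidity for hyperbolic stationary measures is due to Brown and Rodriguez Hertz \cite{BRH} on real surfaces and to Roda \cite{Ro} on complex surfaces, the latter building on \cite{BEFR,CD1}. We use Roda's theorem as a black box, in the form adapted to $\C^2$ in \cite{N}; it is stated as Theorem \ref{roda}. Without hyperbolicity, invariant measures have been classified on projective surfaces \cite{CD2} and on Markov surfaces \cite{CDM} for groups containing parabolic elements, which are not available here.

The closest work is Dujardin's \cite{Du}. He proves Corollary \ref{corC} for measures of positive entropy when $f$ is not conservative. For measures of maximal entropy of conservative maps, he proves it when the Julia set is disconnected, and conjectures the general case \cite[Section 3]{Du}. He also obtains Theorem \ref{thmB} for non-conservative purely loxodromic groups, up to an exceptional case \cite[Theorem 4.1]{Du}. We do not settle his question whether all compact invariant sets are finite \cite[Question 4.3]{Du}.

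Iterated commutators of maps close to the identity were studied by Ghys \cite{Gh}, and flows in the closure of a pseudogroup were obtained by Loray and Rebelo \cite{LR} in the presence of a contraction. Producing such maps by pigeonhole from slow growth of derivatives is an idea found in \cite{HKR}. Their embedding in flows goes back to Neishtadt, and we follow Gelfreich and Vieiro \cite{GV}. The passage to finer scales is in the spirit of the Solovay--Kitaev algorithm, and the tangency argument in that of Bony \cite{Bo}. The change of absolute value is borrowed from Tits \cite{Ti}. For the standard consequences of uniform expansion, see \cite{Ch,BEFR2}.

\subsection{Organization of the paper}
Section \ref{sec2} sets up the group, and Section \ref{sec3} excludes rotation domains. Section \ref{sec4} produces elements close to the identity. Theorems \ref{thmD}, \ref{thmA} and \ref{thmB} are proved in Sections \ref{sec5}, \ref{sec6} and \ref{sec7} respectively.

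\section{Reduction to a free group}\label{sec2}

We fix the group to be studied, derive two consequences of its normal forms, and state the results on stationary measures that we need.

\subsection{Normal forms}
A non-elementary group contains a purely loxodromic free group of rank two \cite{La}. Two non-commuting elements of its commutator subgroup generate another one, whose elements have Jacobian $1$. It suffices to prove Theorem \ref{thmA} for such a group $\Gamma$, which is fixed until the end of Section \ref{sec6}. ``Invariant'' means $\Gamma$-invariant, $|g|$ is the word length, and $\mu$ is the uniform measure on the two generators and their inverses.

Each $f\in\Gamma\setminus\{1\}$ has finitely many fixed points, and its bounded orbits lie in a closed ball $B$, which carries all $f$-invariant measures \cite{FM}. Hence the set of points with bounded $\Gamma$-orbit is $K=\bigcap_{g\in\Gamma}g(B)$. It is compact and polynomially convex, and it carries all invariant measures.

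The group $G$ is the amalgamated product of its affine and elementary subgroups $\mathrm{Aff}$ and $\mathrm{El}$. The group $\Gamma$ acts freely and cocompactly on a subtree $\mathcal T$ of the Bass--Serre tree. An edge $\tau$ of $\mathcal T$ is a coset of $\mathrm{Aff}\cap\mathrm{El}$; choose representatives $\phi_\tau$ such that $\phi_{g\tau}=g\phi_\tau$. If $(\tau_j)$ is a geodesic and $\tau_0,\tau_1$ meet at an elementary vertex, the maps $\phi_{\tau_{2j+2}}^{-1}\phi_{\tau_{2j}}$ lie in a fixed finite set $\mathcal H$ of products $ae$, with $a\in\mathrm{Aff}\setminus\mathrm{El}$ and $e\in\mathrm{El}\setminus\mathrm{Aff}$. These maps have a common filtration, see \cite[Proposition 3.1]{N}. Namely, for suitable $\eta$ and $R$, set
$$V^+=\{\|z\|\geq R,\ |y|\geq\eta|x|\},\qquad V^-=\{\|z\|\geq R,\ |y|\leq 2\eta|x|\}.$$
Then every $h\in\mathcal H$ maps $V^+$ into itself and at least doubles the norm there, and $h^{-1}$ does the same on $V^-$.

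For an end $\alpha$ of $\mathcal T$, let $K_\alpha$ be the set of $z$ such that $\phi_\tau^{-1}(z)$ remains bounded along a ray converging to $\alpha$. We have $g(K_\alpha)=K_{g\alpha}$. The filtration shows that $K_\alpha$ is closed and that $K_\alpha\cap K_{\alpha'}$ is bounded for $\alpha\neq\alpha'$. It also shows that $z\in K_\alpha$ whenever $(g_n^{-1})$ is a quasi-geodesic of $\Gamma$ converging to $\alpha$ and $(g_n(z))$ is bounded.

\begin{lem}\label{rado}
Let $\xi\colon\C\to K_\alpha$ and $\xi'\colon\C\to K_{\alpha'}$ be injective holomorphic immersions whose images have uncountable intersection. Then $\alpha=\alpha'$.
\end{lem}

\begin{proof}
The set $D$ of $t\in\C$ where the germ of $\xi$ is also a germ of the curve $\xi'$ is open and non-empty. The holomorphic function $\varphi=\xi'^{-1}\circ\xi$ tends to infinity at $\partial D$. By Rad\'o's theorem, $1/\varphi$ extended by $0$ is holomorphic near $\partial D$, so $\C\setminus D$ is discrete. Thus $\xi(\C)\subset K_\alpha\cap K_{\alpha'}$, and this set is unbounded by Liouville's theorem.
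\end{proof}

\begin{lem}\label{loj}
There is $C>0$ with the following property. Let $w\in\Gamma\setminus\{1\}$, $m=e^{C|w|}$ and $0<\delta\leq1$. Every $\delta$-separated subset of $K$ with more than $m$ elements contains a point $z$ with $|w(z)-z|\geq(\delta/m)^m$.
\end{lem}

\begin{proof}
Choose an edge $\tau$ on the axis of $w$, at distance $O(|w|)$ from a base edge. Then $w_0=\phi_\tau^{-1}w\phi_\tau$ is a product of $O(|w|)$ elements of $\mathcal H$, and $\phi_\tau^{-1}$ is $e^{O(|w|)}$-bi-Lipschitz on $K$. By the filtration, $\Psi=w_0-\id$ satisfies $|\Psi|\geq1$ outside a fixed ball. So $\Psi$ is a branched covering over the unit ball, of degree at most $m_0=e^{O(|w|)}$.

The polynomial $\chi(t,\zeta)=\prod_{\Psi(z)=\zeta}(t-x(z))$ is holomorphic in $\zeta$, and is bounded by $C^{m_0}$ for bounded $t$. Since $\chi(x(z),\Psi(z))=0$, the Schwarz lemma gives $|\chi(x(z),0)|\leq C^{m_0}|\Psi(z)|$. The same holds for $y$. Thus, for $\theta<1$, the set $\{|\Psi|\leq\theta\}$ is covered by $m_0^2$ balls of radius $C\theta^{1/m_0}$, and the lemma follows.
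\end{proof}

\subsection{Measure rigidity}
The stable manifolds of a compactly supported hyperbolic stationary measure are injectively immersed copies of $\C$ \cite{CD1}. Their parametrizations are unique up to affine maps.

\begin{thm}[Roda, Nerri\`ere]\label{roda}
Let $\mu'$ be a finitely supported, non-elementary and non-dissipative measure on $G$, and let $\nu$ be a compactly supported ergodic $\mu'$-stationary measure. If $\nu$ is hyperbolic, assume that two independent itineraries almost surely give distinct stable manifolds, and likewise for the reversed walk. This is automatic when $\mu'$ is purely loxodromic. Then $\nu$ is invariant under the support of $\mu'$.

If moreover $\nu$ is hyperbolic and non-atomic, then its leafwise measures on stable manifolds are almost surely equivalent to Lebesgue measure on $\C$ or on a real line of $\C$. The same holds for unstable manifolds.
\end{thm}

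See \cite[Sections 1.1 and 2.6]{Ro} and \cite[Section 5]{N}; the description of leafwise measures is also recalled in \cite[Section 3]{Du}. In particular, all $\mu$-stationary measures on $K$ are invariant. We also use that $\Gamma$ has only finitely many finite orbits. This is \cite[Section 5.5]{N}, which rests on theorems of Dujardin--Favre and Abboud.

\section{Rotation domains}\label{sec3}

An invariant ball on which the group acts through $\mathrm{SU}_2$ would contradict Theorem \ref{thmA}. Its existence was asked about in \cite[Question 1.14]{CD3}, and we must exclude it first.

\begin{lem}\label{nonlin}
Let $\Gamma_1\subset\Gamma$ be a finitely generated non-abelian subgroup fixing the origin, with linear parts $L_g$ in $\mathrm{SU}_2$. There is no formal diffeomorphism $\phi$ such that $g\circ\phi=\phi\circ L_g$ for all $g\in\Gamma_1$.
\end{lem}

\begin{proof}
Suppose that $\phi$ exists. Then $L$ is faithful. So the eigenvalues $\lambda_g^{\pm1}$ of $L_g$ are not roots of unity for $g\neq1$, and non-commuting elements have no common eigenline. By \cite[Lemma 4.1]{Ti}, we may embed the countable field generated by all coefficients and eigenvalues in $k=\C$ or $k=\C_p$, in such a way that $|\lambda_h|>1$ for some $h$. We work over $k$. Let $d_h$ be the dynamical degree of $h$.

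\emph{Step 1: for every $h$ with $|\lambda_h|>1$, the map $\phi$ is entire of order $\rho_h=\log d_h/\log|\lambda_h|$.}
Let $g_1=h^N$ and $g_2=\gamma h^N\gamma^{-1}$, where $\gamma$ does not commute with $h$ and $N$ is large. The maps $L_{g_i}$ contract a neighbourhood of their two attracting directions in $\mathbb P^1(k)$, and define a Cantor set. Let $\Sigma\subset k^2$ be the cone over it. Each $v\in\Sigma$ is of the form $L_{g_i}v'$, with $v'\in\Sigma$ and $|v|\geq\Lambda|v'|$, where $\Lambda=c|\lambda_h|^N$.

Let $m_n$ be the supremum of the degree $n$ part of $\phi$ on the unit vectors of $\Sigma$. The identity $\phi(tv)=g_i(\phi(tv'))$ gives
$$m_n\leq\Lambda^{-n}\Big(Cm_n+[t^n]\,Q\big(\textstyle\sum_j m_jt^j\big)\Big),$$
where $Q$ is a polynomial with non-negative coefficients and no terms of degree $\leq1$. By the method of majorants, $\sum m_nt^n$ has positive radius of convergence. The same identity then shows that $\phi$ is entire on the lines of $\Sigma$, with $\log^+|\phi(v)|\leq C(1+|v|)^\rho$, where $\rho=\log(\max\deg g_i)/\log\Lambda$. Hence $m_n\leq C^nn^{-n/\rho}$.

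A homogeneous polynomial of degree $n$ bounded by $1$ on the unit vectors of $\Sigma$ is bounded by $C^n$ on the unit ball. Indeed, apply Lagrange interpolation with one node in each of the $2^j\asymp n$ cylinders of generation $j$: the distances from a node to the others have product at least $\prod_i c^{i2^{j-i}}\geq C^{-n}$. So $\phi$ is entire of order at most $\rho$, and $\rho\to\rho_h$ as $N\to\infty$.

Conversely, choose coordinates in which $h$ is a product of H\'enon maps. On the unstable eigenline, $\phi$ is unbounded and its values have bounded backward orbits. The filtration of $h$ gives $\log|\phi(\lambda_h^nv)|\asymp d_h^n$ for some $v$ on this line. So the order is exactly $\rho_h$.

\emph{Step 2: the case $k=\C$.}
Take non-commuting $a,b$ with $|\lambda_a|,|\lambda_b|>1$. For large $n$ and $m$, the cancellations in the cyclically reduced form of $a^nb^m$ do not depend on $n$ and $m$, so $d_{a^nb^m}=c\,d_a^nd_b^m$. By Step 1, $|\lambda_{a^nb^m}|=c'|\lambda_a|^n|\lambda_b|^m$. Letting $m\to\infty$ in the trace of $L_a^nL_b^m$, we find that $|\alpha+\beta\lambda_a^{-2n}|=c'$ for all large $n$. Here $\alpha\beta\neq0$, because $L_a$ and $L_b$ have no common eigenline. This is impossible, since the term $|\beta|^2|\lambda_a|^{-4n}$ in the square cannot be cancelled by exponentials of other moduli.

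\emph{Step 3: the case $k=\C_p$.}
Use eigencoordinates $(z,w)$ for $L_h$ at the source, with $w=0$ the unstable line, and H\'enon coordinates for $h$ at the target. Write $\phi=(\phi_1,\phi_2)$, and add constants so that $\phi_i(0)\neq0$. The Jacobian of $\phi$ is $L$-invariant, hence constant. Let $u_i(r,s)$ be the logarithm of the supremum of $|\phi_i|$ on $\{|z|\leq e^r,|w|\leq e^s\}$. It is convex, piecewise affine, non-decreasing and bounded below. Its gradient is the exponent of the dominant monomial of $\phi_i$. Put $M=\max(r,s)$. By Step 1, applied on both axes, $u=\max(u_1,u_2)$ lies between $e^{cM}$ and $e^{CM}$ for large $M$. The gradients are then bounded by $e^{CM}$.

Consider a point where both $\phi_i$ have a single dominant monomial, and let $\Delta$ be the determinant of the two gradients. On the corresponding torus, $\phi_i$ is a monomial times the exponential of a Laurent series. Hence the constant term of $zw\,\mathrm{Jac}(\phi)/(\phi_1\phi_2)$ is $\Delta$. If $\Delta\neq0$, this gives
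$$u_1+u_2\leq r+s-\log|\Delta|_p+C\leq CM,$$
which is false for large $M$. So the two gradients are proportional when $M$ is large. Therefore $u_1$ and $u_2$ are both constant along the connected curve $\{u=t\}$, for generic large $t$. But the filtration of $h$ gives $u_2>u_1$ at the end $s\to-\infty$ of this curve, and $u_1>u_2$ at the end $r\to-\infty$.
\end{proof}

\begin{prop}\label{interior}
The set $K$ has empty interior.
\end{prop}

\begin{proof}
A component $U$ of the interior of $K$ is pseudoconvex. Its stabilizer has finite index, as $\Gamma$ preserves volume. Limits of elements of the stabilizer have Jacobian $1$, so they are automorphisms of $U$. By Cartan's theorem, the closure of the stabilizer in $\mathrm{Aut}(U)$ is a compact Lie group. Its identity component $H$ contains a finite index subgroup $\Gamma_1$ of $\Gamma$.

By averaging, $U$ has a smooth $H$-invariant strictly plurisubharmonic exhaustion. An $H$-orbit $O$ on which it is minimal is totally real. If $\dim O=2$, then $\Omega|_O$ is invariant and nowhere zero, so $\int_O\Omega\neq0$, although $\Omega$ is exact. If $\dim O=1$, the commutators of $\Gamma_1$ fix the circle $O$ pointwise, which is impossible. So $O$ is a fixed point. The compact group $H$ is linearizable there, and this contradicts Lemma \ref{nonlin}.
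\end{proof}

\section{Uniform expansion}\label{sec4}

We prove the following statement, and deduce that $\Gamma$ is not locally discrete.

\begin{prop}\label{zero}
Every non-empty perfect compact invariant set $X$ carries an ergodic invariant measure whose Lyapunov exponents vanish.
\end{prop}

The two exponents of an ergodic measure are opposite. Until the end of Section \ref{half}, we assume for a contradiction that all ergodic invariant measures on $X$ are hyperbolic.

\subsection{Uniform estimates}
Suppose that an invariant measure $\nu$ admits a measurable invariant field of finite sets of complex lines. Since $\mu$ is symmetric, the mean of $\log|Dg|_L|$ over these lines $L$, over $\nu$ and over $\mu^{*n}$ is zero.

We claim that there is $n_0$ such that
\begin{equation}\label{UE}
\mathbb E\log|Df^{n_0}_\omega(z)v|\geq1\qquad\text{for all }z\in X\text{ and }|v|=1.
\end{equation}
Otherwise there is an ergodic stationary measure on the projectivized tangent bundle with non-positive mean expansion. It is carried by stable directions, which are thus independent of $\omega$. They form an invariant line field with negative exponent, against the previous remark. By that remark and \eqref{UE}, no invariant measure on $X$ admits a measurable invariant field of finite sets of complex lines.

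Put $\Lambda_j=|Df^j_\omega(z)v|$. By \eqref{UE}, there are $s,c>0$ such that $\mathbb E(\Lambda_j/\Lambda_k)^s\leq Ce^{-c(k-j)}$ for $j\leq k$. Fix a small $\chi>0$ and $\eta=\chi/10$. By Markov's inequality, each of the systems
\begin{align}
\Lambda_j/\Lambda_k&\leq Qe^{\eta j}e^{-\chi(k-j)}&&(0\leq j\leq k),\label{temp1}\\
\Lambda_j/\Lambda_k&\leq Qe^{\eta(n-k)}e^{-\chi(k-j)}&&(0\leq j\leq k\leq n)\label{temp2}
\end{align}
holds with probability tending to $1$ as $Q\to\infty$, uniformly in $z$, $v$ and $n$. In unitary frames adapted to the images of $v$, the cocycle is triangular. Thus, along the orbit,
\begin{equation}\label{triang}
\|D(f_{k-1}\cdots f_j)\|\leq C\frac{\Lambda_k}{\Lambda_j}\sum_{i=j}^k\Big(\frac{\Lambda_j}{\Lambda_i}\Big)^2.
\end{equation}

\begin{lem}\label{pesin}
\begin{enumerate}
\item For every $z\in X$, the stable line $E^s(\omega,z)$ exists almost surely. Its law is non-atomic and continuous in $z$. With probability tending to $1$ as $r\to0$, uniformly in $z$ and $v$, this line makes an angle at least $r$ with $\C v$ and the local stable manifold has size at least $r$.
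\item Let $\varphi$ map the disc $\mathbb D_r$ holomorphically to $B(z,1)$, with $\varphi(0)=z$ and $\varphi'(0)=v$. Under \eqref{temp2}, the map $t\mapsto f^n_\omega\varphi(t/\Lambda_n)$ sends $\mathbb D_{r'}$ into $B(f^n_\omega z,1)$, where $r'$ depends only on $r$ and $Q$.
\item Let $z_k\in X$, let $v_k\to v$ be unit vectors, and let $s_k\to0^+$. There are $g_k\in\Gamma$ such that a subsequence of the maps $\zeta\mapsto g_k(z_k+s_k\zeta)$ converges on $\C^2$ to $\xi\circ\ell$. Here $\ell$ is a linear form with $\ell(v)\neq0$, and $\xi$ is an entire curve of finite order with $\xi'(0)\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Assume \eqref{temp1}. In the adapted frame at time $j$, the stable line is spanned by $(\tau_j,1)$, where $\tau_j$ is a series dominated by $C\sum_{i\geq j}(\Lambda_j/\Lambda_i)^2\leq CQ^2e^{2\eta j}$. This vector is contracted between times $j$ and $k$ by a factor $O((1+|\tau_k|)\Lambda_j/\Lambda_k)$. So the orbit is hyperbolic with tempered constants depending only on $Q$, and Pesin's stable manifold theorem applies. The bound on $\tau_0$ gives the angle estimate, and hence the absence of atoms. The uniform convergence in probability of the series $\tau_0$ gives continuity.

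(2) We show by induction on $j$ that $|f^j_\omega\varphi(t/\Lambda_n)-f^j_\omega z|\leq2|t|\Lambda_j/\Lambda_n$. The non-linear error created at time $i$ is $O((|t|\Lambda_i/\Lambda_n)^2)$. By \eqref{temp2} and \eqref{triang}, these errors add up at time $j$ to $O(Q^3|t|^2\Lambda_j/\Lambda_n)$. This closes the induction for small $t$.

(3) By \eqref{UE}, we can choose $\omega$ by blocks of length $n_0$, each expanding the current image of $v_k$ by a factor at least $e$. Stop at the first time $n$ with $\Lambda_n\geq1/s_k$, and let $g_k=f^n_\omega$. The sum in \eqref{triang} is now bounded. As in (2), $f^j_\omega(z_k+s_k\zeta)$ differs from its affine part by $O(t_j^2)$, as long as $t_j=|\zeta|\Lambda_j/\Lambda_n$ is small. This holds until time $n-O(\log(2+|\zeta|))$, so there is a limit, of finite order. Replacing $f^{n-i}_\omega$ by its affine part changes the limit near $0$ by $O(e^{-ci})$. Since these affine parts have Jacobian $s_k^2\to0$, the limit factors through a linear form.
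\end{proof}

\subsection{Real planes}
If $F\subset X$ is a finite orbit, the moment bound shows that $V=\mathrm{dist}(\cdot,F)^{-s}$ satisfies $\mathbb EV(f^n_\omega z)\leq V(z)/2+C$ on $X\setminus F$, for some $n$. So the Ces\`aro limits of the walk started at a point of infinite orbit have no atoms. Let $\nu$ be a non-atomic ergodic invariant measure on $X$, with support $Y$.

An entire curve cannot lie in $Y$. By Theorem \ref{roda}, the stable and unstable leafwise measures of $\nu$ are therefore carried by real lines, whose images lie in $Y$. Let $e^s$ and $e^u$ be their tangent directions. By ergodicity, the argument of $\Omega(e^u,e^s)$ is constant modulo $\pi$. After multiplying $\Omega$ by a constant, it is zero. Given $z$, the directions $e^u$ and $e^s$ are independent with the same law, because $\nu$ is invariant and $\mu$ is symmetric. This law is non-atomic, so it is carried by a totally real plane $\Pi_z$ on which $\Omega$ is real. The field $\Pi_z$ is invariant.

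Let $\tilde Y$ be the support of the image of $\nu$ under $z\mapsto(z,\Pi_z)$, in the bundle of real planes. It is compact and invariant. Let $(z,\Pi)\in\tilde Y$. Then $\Omega$ is real on $\Pi$, and by Lemma \ref{pesin}(1), $E^s(\omega,z)$ meets $\Pi$ non-trivially almost surely. So $\Pi$ is totally real. Three complex lines meeting $\Pi$ determine it up to a complex scalar, so the fiber of $\tilde Y$ over $z$ is contained in $\{\Pi,i\Pi\}$. In particular, $\tilde Y\to Y$ is locally injective.

Through every $(z,\Pi)\in\tilde Y$ pass two arcs of $\tilde Y$, whose projections are analytic with independent tangent vectors in $\Pi$. Indeed, at $\nu$-typical points, Lemma \ref{pesin}(1) gives two real stable arcs with uniform size and angle, and we pass to the limit. These arcs lift continuously, since only one of the two possible planes contains their tangent vector.

When Lemma \ref{pesin}(3) is applied at points $(z_k,\Pi_k)\to(z,\Pi)$ of $\tilde Y$, with $v_k\in\Pi_k$, the images of $\Pi_k$ converge to a totally real plane $\Pi_\infty$. We can then normalize $\ell$ so that $\ell(\Pi)=\R$ and $\xi'(0)\in\Pi_\infty$.

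\subsection{Half-discs}\label{half}
A \textbf{half-disc} of size $r$ at $(z,\Pi)\in\tilde Y$ is a holomorphic map $\varphi\colon\mathbb D_r\to B(z,1)$ such that $\varphi(0)=z$, $\varphi'(0)$ is a unit vector of $\Pi$, and $\varphi(t)\in K$ for $\im t\geq0$.

\begin{lem}\label{nohalf}
There are no half-discs.
\end{lem}

\begin{proof}
Start the walk on $\tilde Y$ at a point with a half-disc. The set of points having a half-disc of size $r$ is closed. By Lemma \ref{pesin}(2), a Ces\`aro limit of the walk is carried by points having a half-disc. Its projection to $Y$ is stationary, hence invariant.

At each such point, the vectors $\varphi'(0)$ generate a closed convex cone in $\Pi$, and these cones are permuted by $\Gamma$. If none of them were equal to $\Pi$, their boundaries would give an invariant field of finite sets of lines, which is impossible. So at some $(z,\Pi)$ the vectors $\varphi'(0)$ positively span $\Pi$. Apply Lemma \ref{pesin}(3) at this point. The form $\ell$ takes both signs on these vectors, so $\xi$ maps both the upper and the lower half-plane into $K$. This contradicts Liouville's theorem.
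\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}]
Let $(z_k,\Pi_k)$ and $(z'_k,\Pi'_k)$ converge to the same point $(z,\Pi)$ of $\tilde Y$. Put $s_k=|z_k'-z_k|$, and assume that $(z'_k-z_k)/s_k\to v_1+iv_2$ with $v_1,v_2\in\Pi$. We claim that $v_2=0$.

If not, apply Lemma \ref{pesin}(3) with vectors of $\Pi_k$ converging to $v_2/|v_2|$. After rescaling, the arcs through $z_k$ and $z'_k$ converge to real lines parallel to $\Pi$, and one in each pair is not killed by $\ell$. So $\xi$ maps the two distinct lines $\R$ and $\R+i\ell(v_2)$ into $Y$. By the Phragm\'en--Lindel\"of principle, it maps the strip between them into the polynomial hull of $Y$, hence into $K$. This gives a half-disc at $(\xi(0),\Pi_\infty)$, which proves the claim.

Thus a neighbourhood of $(z,\Pi)$ in $\tilde Y$ projects to a Lipschitz graph over a locally closed subset of $\Pi$. Two transverse arcs pass through every point of this subset, so no disc in its complement can touch it. Hence it is a neighbourhood of the projection of $z$. It follows that $\tilde Y$ is a closed $C^1$ surface, immersed in $\C^2$ with tangent planes $\Pi$. The exact form $\Omega$ is real and nowhere zero on it, which contradicts Stokes' formula.
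\end{proof}

\subsection{Non-discreteness}

\begin{cor}\label{near}
Let $X$ be a non-empty perfect compact invariant set, and $\eps>0$. There are $q\in X$, $\rho\in(0,1)$ and non-commuting $a,b\in\Gamma$ such that $|a-\id|$ and $|b-\id|$ are at most $\eps\rho$ on $B(q,\rho)$.
\end{cor}

\begin{proof}
By Kesten's theorem, $\mu^{*n}(g)\leq e^{-hn}$ for all $g$ and some $h>0$. Let $\eta=h/1000$, and let $q$ be typical for the measure of Proposition \ref{zero}. For large $n$, with probability at least $1/2$, we have $\|Df^j_\omega(q)\|\leq e^{\eta n}$ for all $j\leq n$. The partial products then have derivative at most $e^{2\eta n}$, and by induction $f^n_\omega$ is bounded on $B(q,e^{-5\eta n})$. Its second derivative is $O(e^{6\eta n})$ on the half ball.

This gives at least $e^{hn}/2$ elements $g$. By pigeonhole, $e^{hn/2}$ of them have the same $g(q)$ and $Dg(q)$ up to $e^{-20\eta n}$. For two of these, $|g^{-1}g'-\id|=O(e^{-13\eta n})$ on $B(q,e^{-10\eta n})$. A cyclic subgroup has only $O(n)$ elements of length at most $2n$, so these quotients do not all commute.
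\end{proof}

\section{Flows in the closure of the group}\label{sec5}

We prove Theorem \ref{thmD}, together with its analogue for $1$-jets. Given a small $\eps>0$, we set $J=\lfloor\eps^{-1/100}\rfloor$ and $T=\eps^{-1/10}$. A quantity is \textbf{negligible} if it is $O(\exp(-\eps^{-c}))$ for an absolute constant $c>0$. We write $\approx$ for equality up to a negligible error in the supremum norm.

\subsection{Logarithms}
For a holomorphic map $g$ close to the identity, we consider the vector field
$$\Log g=\sum_{j=1}^J\frac{(-1)^{j-1}}{j}(g^*-1)^j\,\id .$$

\begin{lem}\label{log}
Let $g$ be a holomorphic map and $u$ a holomorphic vector field on a ball of $\C^m$ of radius in $[1/10,1]$. Assume $\|g-\id\|\leq\eps^{1/2}$ and $\|u\|\leq\eps^{1/2}$. On the ball with radius smaller by $J^{-2}$, we have $\|\Log g\|\leq2\|g-\id\|$ and $\exp\Log g\approx g$. Moreover, $\exp u\approx g$ implies $u\approx\Log g$.
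\end{lem}

\begin{proof}
By Cauchy's estimates, $g^*-1$ has norm $O(J^3\|g-\id\|)$ when the radius is decreased by $J^{-3}/2$. This gives the first bound. It also shows that $\Log$ is a bounded holomorphic function of $g$ for $\|g-\id\|\leq\eps^{1/4}$, so it is Lipschitz for $\|g-\id\|\leq 2\eps^{1/2}$.

Let $g_t=\id+t(g-\id)$. The logarithm of a formal automorphism is a derivation, so the identities $\exp\Log g_t=g_t$ and $\Log\exp(tu)=tu$ hold modulo $t^{J+1}$. The Schwarz lemma on $|t|\leq\eps^{-1/5}$ bounds the errors at $t=1$ by $O(\eps^{J/5})$.
\end{proof}

Thus, up to negligible errors, logarithms commute with changes of coordinates, and they do not change when $\eps$ is replaced by a fixed power. They are also divergence free up to a negligible error when $g$ has Jacobian $1$. To see this, apply the last assertion to $(z,t)\mapsto(g(z),t)$ and the field $(u,t\operatorname{div}u)$, where $u=\Log g$.

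We will use the following interpolation formula. There are real numbers $c_i$, indexed by the integers $|i|\leq T$, such that
\begin{equation}\label{interp}
\sum|c_i|\leq2J^2/T\qquad\text{and}\qquad F'(0)\approx\sum c_iF(i)
\end{equation}
for every holomorphic function $F$ bounded by $1$ on $|s|<2T$. Indeed, let $Q$ be a polynomial of degree $J$. Markov's inequality on $[-T,T]$ reads $\|Q'\|\leq J^2\|Q\|/T$. It implies $\|Q\|\leq2\max|Q(i)|$, and so $|Q'(0)|\leq(2J^2/T)\max|Q(i)|$. The $c_i$ are obtained by duality, and $F$ is $O(2^{-J})$-close to its Taylor polynomial on $|s|\leq T$.

\subsection{Windows}
A \textbf{window} is a triple $(z,\rho,\eps)$ with $\rho\leq1$. Its \textbf{elements} are the $g\in\Gamma$ such that $|g-\id|\leq\eps\rho$ on $B(z,\rho)$. In this subsection, we rescale $B(z,\rho)$ to the unit ball.

For $0\leq k\leq J$, let $\Gamma_k$ be the set of $g\in\Gamma$ such that $|g-\id|\leq\eps^{1+k/2}$ on the ball of radius $1-k/(10J)$. Let $\cC$ be the convex hull of the fields $\pm\Log g$ for $g\in\bigcup_{k\geq0}\Gamma_k$. Define $\cC'$ in the same way from $\bigcup_{k\geq1}\Gamma_k$. All inclusions below are meant up to negligible errors, on a ball of radius at least $2/3$.

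\begin{lem}\label{bracket}
We have $[\cC,\cC]\subset\eps^{1/10}\cC'$. If $g$ and $h$ commute, then $[\Log g,\Log h]\approx0$.
\end{lem}

\begin{proof}
Let $u=\Log g$ and $v=\Log h$, with $g\in\Gamma_k$, $h\in\Gamma_l$ and $l\leq k$. If $k=J$, then $u$ is negligible. Otherwise, for integers $|s|,|t|\leq T$, the commutator $[g^s,h^t]$ is within $CT^2J\eps^{2+k/2}$ of the identity on the ball of radius $1-(k+1)/(10J)$. So it belongs to $\Gamma_{k+1}$.

The field $\Log[\exp(su),\exp(tv)]$ is holomorphic and bounded for $|s|,|t|<2T$. Its mixed derivative at the origin is $\pm[u,v]$, and its values at integer points are $\approx\Log[g^s,h^t]$. We conclude by applying \eqref{interp} in both variables, since $(2J^2/T)^2\leq\eps^{1/10}$.
\end{proof}

Let $\cG(R)$ be the set of time-one maps of time-dependent fields with values in $R\,\cC$. Then $\cG(R)\cG(R')\subset\cG(R+R')$. A \textbf{bracket of depth $i+1$} is the bracket of two brackets of depth $i$, and those of depth $0$ are the given fields. \textbf{Words of depth $i$} are defined in the same way with commutators, starting from the given maps and their inverses.

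\begin{lem}\label{round}
\begin{enumerate}
\item If $\Phi\in\cG(R)$, $R\leq\eps^{-1/30}$ and $u\in\cC$, then $\Phi_*u-u\in2R\eps^{1/10}\cC$.
\item There is $R=O(J^2)$, $R\geq1$, such that every $\Phi\in\cG(2R)$ satisfies $\Phi\approx\Phi'\circ\gamma$ for some $\Phi'\in\cG(R)$ and $\gamma\in\Gamma$.
\item Up to a negligible error, a word of depth $i$ in elements of the window is the time-one map of a field with values in $C_i\cC_i$. Here $C_i$ is a constant, and $\cC_i$ is the convex hull of the brackets of depth $i$ of elements of $\cC$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Expand $\Phi_*u$ in iterated integrals of brackets up to order $J$. By Lemma \ref{bracket}, the term of order $j$ lies in $(R\eps^{1/10})^j\cC$, and the remainder is negligible. The errors do not accumulate: each further bracket costs $1/(10J)$ in radius and multiplies them by $O(JR\eps)<1$.

(2) By Taylor truncation, $\cC$ is at negligible distance from a real vector space of dimension $N=O(J^2)$. Let $R=N+2$. By Carath\'eodory's theorem, the time average of the field generating $\Phi$ is $\approx\sum_{i=0}^Nc_i\Log g_i$, with $\sum|c_i|\leq2R$. Round $c_i$ towards zero to an integer $n_i$, and set $\gamma=\prod g_i^{n_i}$. Then $\Phi\gamma^{-1}$ is the time-one map of a field $u_t\in4R\,\cC$ whose average lies in $(N+1)\cC$.

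Let $\Psi_s$ be the time-one map of $su_t$. The generator of the path $s\mapsto\Psi_s$ is the integral over $t$ of push-forwards of $u_t$ by elements of $\cG(4R)$. By (1), it lies in $(N+1+32R^2\eps^{1/10})\cC\subset R\,\cC$.

(3) Let $\Phi_s$ and $\Psi_t$ be generated by $u_s$ and $v_t$ in $C_i\cC_i$. The path $s\mapsto[\Phi_s,\Psi_1]$ is generated by $u_s-(\Phi_s\Psi_1\Phi_s^{-1})_*u_s$. This field is an integral over $t$ of push-forwards of $\pm[(\Phi_s)_*v_t,u_s]$. Push-forwards commute with brackets and, by (1), map $\cC$ into $2\cC$. The result follows by induction.
\end{proof}

\subsection{Persistence of deep brackets}
A \textbf{deep field} of a window is a bracket of depth $24$ of logarithms of its elements. For a vector field $Z$, put $j^0_zZ=Z(z)$ and $j^1_zZ=(Z(z),DZ(z))$. For $i\in\{0,1\}$, let
$$D^i_k(z,\rho,\eps)=\sup|j^i_zZ_1\wedge\dots\wedge j^i_zZ_k|,$$
where the $Z_l$ are deep fields, the exterior product is over $\R$, and the norm is taken in the rescaled coordinates.

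\begin{lem}\label{key}
There are absolute constants $\beta,\eps_*,C>0$ with the following property. If $\eps<\eps_*$ and $D=D^i_k(z,\rho,\eps)>\exp(-\eps^{-\beta})$, then
$$D^i_k(z,\rho/2,\eps^{4/3})\geq D^C.$$
The lower bound $D^C$ is also reached by $k$ fields of the form $[Z',Z'']$, with $Z'$ and $Z''$ deep for $(z,\rho/2,2\eps)$.
\end{lem}

\begin{proof}
Let $\fL$ be a complex Lie algebra of formal vector fields at $0\in\C^n$, with $n\leq12$. We first show that the derived algebras $\fL^{(24)}$ and $\fL^{(25)}$ have the same values at $0$. Let $\fL_0$ be the subalgebra of fields vanishing at $0$. Then $\mathfrak k=\fL_0+\fL^{(25)}$ is a subalgebra of codimension $n'\leq12$. By the realization theorem \cite{Bl}, the quotient of $\fL$ by the largest ideal contained in $\mathfrak k$ embeds in the algebra of formal vector fields in $n'$ variables. This quotient is solvable. A solvable algebra of formal vector fields in $n'$ variables has derived length at most $2n'$ \cite{MP}. So $\fL^{(24)}\subset\mathfrak k$.

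Now regard the Taylor coefficients of $k2^{24}$ formal vector fields as indeterminates. Let $f$ be a coordinate of the exterior product, at $0$, of $k$ brackets of depth $24$ in these fields. Consider the analogous polynomials $f_\alpha$ for brackets of depth $24$ whose entries are Lie monomials of length at least $2$. By the first paragraph, $f$ vanishes wherever all the $f_\alpha$ do. The Nullstellensatz holds over $\C$ in countably many variables. Hence $f^N=\sum a_\alpha f_\alpha$ for some $N$ and finitely many polynomials $a_\alpha$.

We apply this to the logarithms, viewed as real fields on $\R^4$ if $i=0$. If $i=1$, we apply it to their lifts $(u(z),Du(z)M)$ to $\C^2\times\mathrm{Mat}_2(\C)=\R^{12}$, at $M=I$. The Taylor coefficients involved are bounded and $D<\eps$. So some $k$ brackets of depth $24$, whose entries are Lie monomials of length between $2$ and an absolute bound, have exterior product at least $D^C$.

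By Lemma \ref{bracket}, each of these entries lies in $\cC'$, and is also a bracket of two elements of $\cC$, up to negligible errors. If $\beta$ and $\eps_*$ are small, these errors are much smaller than $D^C$. The generators of $\cC'$ come from the window $(z,\rho/2,\eps^{4/3})$, and those of $\cC$ from $(z,\rho/2,2\eps)$. Both claims follow by multilinearity.
\end{proof}

A window is \textbf{$(i,k)$-active} if it satisfies the hypothesis of Lemma \ref{key}. After decreasing $\eps_*$, the window $(z,\rho/2,\eps^{4/3})$ is then active too. Let $d^i(z)$ be the largest $k$ for which some window centered at $z$ is $(i,k)$-active, and $0$ if there is none. We write $d=d^0$.

\begin{prop}\label{field}
The functions $d^i$ are lower semicontinuous. There are invariant fields of real subspaces $P^0(z)=P(z)\subset\C^2$ and $P^1(z)\subset\C^2\times\mathrm{Mat}_2(\C)$, of dimensions $d^i(z)$, such that $P$ is the projection of $P^1$ and the following holds.

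Let $X$ be a set on which $d^i$ is constant near $p\in X$. There is $C$ such that, for $z\in X$ near $p$, small $\eps$, and
$$\rho=\eps^{1/10},\qquad r=\exp(-|\log\eps|^C),$$
we have at every $w\in X\cap B(z,\rho/4)$, in the original coordinates:
\begin{enumerate}
\item the jet $j^i_w$ of any deep field of $(z,\rho,\eps)$ is at negligible distance from $P^i(w)$, and so is that of a bracket of two deep fields;
\item some $d^i(p)$ deep fields, and also some $d^i(p)$ brackets of two deep fields, have jets at $w$ whose exterior product is at least $r$.
\end{enumerate}
In particular, $P^i$ is continuous on $X$ near $p$.
\end{prop}

\begin{proof}
Let $k=d^i(p)$, and iterate Lemma \ref{key} from an $(i,k)$-active window at $p$. At step $j$, the radius is $\rho_j=2^{-j}\rho_0$, the level is $\eps_j=\eps_0^{(4/3)^j}$, and $\log(1/D^i_k)=O(C^j)$. For one large $j$, the windows $(w,\rho_j/2,2\eps_j)$ are thus active for all $w$ near $p$. This proves semicontinuity. Iterate from these windows, with uniform constants, until the level is below $\eps^3$. The radius is then a power of $|\log\eps|$, so their elements belong to $(z,\rho,\eps)$. This gives (2).

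If $d^i(w)=k$, the window $W=(w,\eps^{1/4},\eps^{1/2})$ is not $(i,k+1)$-active. By (2) and Cramer's rule, the jets at $w$ of all its deep fields are at negligible distance from a single $k$-plane. The window $W$ contains the elements of $(w,\eps'^{1/10},\eps')$ for all $\eps^2\leq\eps'\leq\eps$. So these planes converge as $\eps\to0$, with negligible increments, to a plane $P^i(w)$. The window $W$ also contains the elements of $(z,\rho,\eps)$ and those defining its set $\cC$. This gives (1).

For fixed $\gamma\in\Gamma$ and small $\eps$, the window $W$ contains the conjugates by $\gamma$ of the elements of $(\gamma^{-1}w,\rho,\eps)$. This gives invariance. The remaining assertions follow from (1) and (2), since $1/r$ times a negligible quantity is negligible.
\end{proof}

By Lemma \ref{bracket}, if $d(z)\geq1$, then every window $(z,\eps^{1/10},\eps)$ with small $\eps$ contains two non-commuting elements.

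\subsection{Closed invariant sets}
The group acts on $\C^2\times\mathrm{Mat}_2(\C)$ by $g(z,M)=(g(z),Dg(z)M)$.

\begin{prop}\label{viable}
Let $X$ be a closed invariant set.
\begin{enumerate}
\item If $d$ is constant on an open subset of $X$ and $v$ is a continuous section of $P$ there, the equation $\dot z=v(z)$ has a local solution in $X$ through each point.
\item Suppose that $d^1$ is constant on an open subset of $X$, and let $(v,A)$ be a continuous section of $P^1$ there. Let $\mathcal X\subset X\times\mathrm{Mat}_2(\C)$ be closed and invariant. The equation $\dot z=v(z)$, $\dot M=A(z)M$ has a local solution in $\mathcal X$ through each point over this subset.
\end{enumerate}
\end{prop}

\begin{proof}
We treat both cases together, with $\mathcal X=X$ in the first. By the viability theorem \cite[Theorem 4.2.10]{CLSW}, it suffices to check that the vector field is orthogonal to the proximal normals of $\mathcal X$. So let $\psi$ be a smooth function with $\psi(x_0)=0$ and $\psi(x)\leq-|x-x_0|^2$ on $\mathcal X$ near $x_0$. We must show that $d\psi(x_0)$ annihilates the field.

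Use the window $(z,\eps^{1/10},\eps)$ at the base point $z$ of $x_0$, and take $R$ from Lemma \ref{round}(2). The maps of $\cG(2R)$, and their lifts, are $O(R\eps)$-close to the identity, and tend to it in the $C^1$ norm. Let
$$m=\sup\{\psi(\Phi x):\ \Phi\in\cG(R),\ x\in\mathcal X,\ |x-x_0|\leq\eps^{1/5}\}\geq0.$$
Choose $(\Phi,x)$ reaching $m$ up to a negligible error. Then $|x-x_0|^2=O(R\eps)$. For $u\in\cC$ and $|t|\leq1$, we have $\Phi\circ\exp(tu)\approx\Phi'\circ\gamma$. The point $\gamma x$ lies in $\mathcal X$, within $\eps^{1/5}$ of $x_0$. Hence $\psi(\Phi\exp(tu)x)\leq m$, up to a negligible error.

By Taylor's formula, $d(\psi\circ\Phi)(x)$ is negligible on $u$. Deep fields lie in $\cC$. By Proposition \ref{field}, $d(\psi\circ\Phi)(x)$ is therefore negligible on the vector field at $x$. We conclude by letting $\eps\to0$.
\end{proof}

Suppose that $X$ is locally a $C^1$ graph with tangent space $P$, and that $d^1$ is constant. Take a section $(v,A)$ where $v$ lifts a constant vector, possibly zero. The equation in (2) then has unique solutions. We call the map $(z(0),I)\mapsto(z(t),M(t))$ a \textbf{transport}. Applying (2) to an orbit closure, we see that \emph{every composition of transports and elements of $\Gamma$ starting at $z$ is a limit of pairs $(g(z),Dg(z))$ with $g\in\Gamma$}. For $v=0$, this holds without assuming that $X$ is a graph.

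We define the \textbf{isotropy} by $\fh(z)=\{A:(0,A)\in P^1(z)\}$.

\begin{lem}\label{iso}
Let $X$ be a closed invariant set on which $d$ and $d^1$ are constant near $p\in X$.
\begin{enumerate}
\item The elements of $\fh(p)$ have trace zero and preserve $P(p)$. If $d(p)\in\{1,2\}$, they do not all vanish on $P(p)$.
\item Let $z_k\in X$ and $z'_k\in\C^2$ converge to $p$, with $(z'_k-z_k)/|z'_k-z_k|\to v$. Then $d(z'_k)\geq\dim(P(p)+\fh(p)v)$ for large $k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $A\in\fh(p)$, the pair $(p,e^{tA})$ is a limit of pairs $(g(p),Dg(p))$. This gives the first claim. Suppose that $\fh(p)$ vanishes on $P(p)$. Then for $(v,A)\in P^1(p)$, the restriction $A|_{P(p)}$ is a linear function of $v$. So, for deep fields, $[Z',Z''](p)$ is up to a negligible error a fixed alternating bilinear function of two vectors of $P(p)$. Its values span a space of dimension at most $\binom{d(p)}2<d(p)$. This contradicts Proposition \ref{field}(2).

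(2) Put $s=|z'_k-z_k|$, and choose $\eps$ so that $r=s^{1/100}$ in Proposition \ref{field}. Negligible terms are then $O(s^{10})$. Up to such terms, every bounded $(e,A)\in P^1(z_k)$ is the jet at $z_k$ of a real combination of deep fields with coefficients $O(1/r)$. The value of this combination at $z'_k$ is $e+o(1)$, and is $s(Av+o(1))$ if $e=0$. Let $n=\dim(P(p)+\fh(p)v)$. We obtain $n$ deep fields whose values at $z'_k$ have exterior product at least $s^5$. So the window $(z'_k,\rho/2,2\eps)$ is $(0,n)$-active.
\end{proof}

\subsection{Existence of active windows}
Together with Propositions \ref{field} and \ref{viable}, the next result proves Theorem \ref{thmD}.

\begin{prop}\label{start}
The function $d$ does not vanish identically on a non-empty perfect compact invariant set $X$.
\end{prop}

\begin{proof}
Assume that $d=0$ on $X$. In any window centered on $X$, the fields of $\cC_{24}$ are then negligible at the center. By Lemma \ref{round}(3), words of depth $24$ move the center by a negligible amount.

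By Corollary \ref{near}, some window $(p_0,\rho_0,\eps_0)$, with $p_0\in X$ and $\eps_0$ as small as we wish, contains non-commuting elements $a_0,b_0$. Since $X$ is perfect, we may assume that $p_0$ has trivial stabilizer. We construct windows $(p_k,\rho_k,\eps_k)$, with $p_k\in\Gamma p_0$, containing non-commuting elements $a_k,b_k$. Let $(w,w')$ be obtained from $(a_k,b_k)$ by applying $24$ times the substitution $(a,b)\mapsto([a,b],[a,b^{-1}])$, and let $(a_{k+1},b_{k+1})$ be obtained by applying it once more. These elements do not commute, and $|a_k|\leq C^{k+1}$.

Let $\delta_k\in(0,\eps_k\rho_k]$ be the larger of the displacements of $p_k$ by $a_k$ and $b_k$, and let $g$ be the element realizing it. By the Schwarz lemma, $a_k$ and $b_k$ belong to the window $(p_k,\delta_k/\eps_k,3\eps_k)$. Consider the points $g^i(p_k)$ for $0\leq i\leq\eps_k^{-1/2}$. All steps of this orbit are within $O(\eps_k^{1/2}\delta_k)$ of the first one, so the points are $\delta_k/2$-separated. Let $q=p_{k+1}$ be the one with the largest displacement by $a_{k+1}$.

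We work in the rescaled coordinates of this window, with $u=\Log g$, so that $|u(q)|\geq\eps_k/2$. The points $g^i(q)$ with $|i|\leq T$ lie in $X$, so $w-\id$ is negligible at each of them. Formula \eqref{interp}, applied to $s\mapsto(w-\id)(\exp(su)q)$, shows that $(Dw(q)-I)u(q)$ is negligible. The same holds for $w'$. Both derivatives have determinant $1$. Up to negligible errors they are thus unipotent with the same fixed vector, and they commute.

Hence the $1$-jets of $a_{k+1}$ and $b_{k+1}$ at $q$ differ from that of the identity by a negligible quantity $\theta$. On the rescaled ball of radius $\sqrt\theta$, these maps are $O(\theta)$-close to the identity. We can therefore take
$$\eps_{k+1}=\exp(-\eps_k^{-c}).$$
So $1/\eps_k$ grows like a tower of exponentials. For large $k$, Lemma \ref{loj} applies to $a_{k+1}$ and the points $g^i(p_k)$. It gives $\delta_{k+1}\geq(\delta_k/2m)^m$ with $m=\exp(C^{k+3})$. Thus $\log\log(1/\delta_k)$ grows at most exponentially in $k$, which contradicts $\delta_k\leq\eps_k$.
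\end{proof}

\section{Invariant surfaces}\label{sec6}

We show that a suitably chosen non-atomic invariant measure lives on a totally real surface, and then that such a surface cannot exist.

\subsection{Peak points}
A \textbf{peak point} of a compact set $X$ is a point where some smooth strictly plurisubharmonic function on $\C^2$ reaches its maximum over $X$. Let $\partial X$ be the closure of the set of peak points. Continuous plurisubharmonic functions have the same maximum on $X$ and on $\partial X$. The set $\partial X$ has dense peak points, and it is invariant if $X$ is. It is also perfect if $X$ is. Indeed, we can make the maximum at a peak point $p$ strict, and then move it slightly by adding a small multiple of $\log(|z-p|^2+\eta)$, with $\eta$ much smaller still.

\begin{lem}\label{sweep}
If some invariant measure has infinite support, there is a non-atomic ergodic invariant measure whose support $Y$ satisfies $Y=\partial Y$.
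\end{lem}

\begin{proof}
Write $\nu\prec\nu'$ if $\int\psi\,d\nu\leq\int\psi\,d\nu'$ for all continuous plurisubharmonic $\psi$. Let $m(\nu)=\int|z|^2d\nu$. For invariant $\nu$, let $\hat m(\nu)$ be the maximum of $m$ over invariant measures $\nu'\succ\nu$. The function $\hat m$ is concave and upper semicontinuous.

Given an invariant $\nu_0$ with infinite support, choose $\nu_1\succ\nu_0$ realizing $\hat m(\nu_0)$. Then $\hat m(\nu_1)=m(\nu_1)$. By concavity, almost all ergodic components of $\nu_1$ satisfy the same equality. The support of $\nu_1$ is infinite, as finite sets are polynomially convex. Since there are finitely many finite orbits, one such component $\nu$ is non-atomic. Let $Y$ be its support.

By the Hahn--Banach theorem, there are probability measures $\nu'\succ\nu$ on $\partial Y$. They form a compact convex set which is stable under convolution by $\mu$. So one of them is stationary, hence invariant, and satisfies $m(\nu')=m(\nu)$. For smooth compactly supported $\psi$ and small $t$, the functions $|z|^2\pm t\psi$ are plurisubharmonic. Therefore $\nu'=\nu$.
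\end{proof}

\subsection{Contracted lines}

\begin{lem}\label{contract}
Let $M$ be a $C^1$ manifold which is open in a compact invariant set, and on which $d\geq1$. Suppose that $M$ carries a continuous invariant field of finite sets of real tangent lines. Let $e$ be a continuous unit section of these lines near a closed ball $M_0\subset M$. It is impossible that, for every $z\in M_0$, some $g\in\Gamma$ maps $z$ into the interior of $M_0$ and satisfies $Dg(z)e(z)=\lambda e(g(z))$ with $|\lambda|<1/2$.
\end{lem}

\begin{proof}
The condition on $g$ is open in $z$, so finitely many elements suffice. Starting from $z\in\operatorname{int}M_0$, we can apply them successively, obtaining products $g_n$ which keep $z$ in $M_0$ and contract $e$ uniformly. As the Jacobian is $1$, this orbit is uniformly hyperbolic. Its stable manifold is an injectively immersed copy of $\C$, which contains the germ at $z$ of every integral curve of $e$. The exponential growth of derivatives forces $(g_n^{-1})$ to be a quasi-geodesic, with uniform constants. It converges to an end $\alpha$, and the stable manifold lies in $K_\alpha$.

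By Lemma \ref{rado}, $\alpha=\alpha(z)$ does not depend on the choices made. For the same reason, $\alpha(g(z))=g\alpha(z)$ whenever $g(z)\in\operatorname{int}M_0$ and $g$ maps the line of $e(z)$ to that of $e(g(z))$. Nearby points allow the same choices for a long time, so $\alpha$ is continuous. The space of ends is totally disconnected, so $\alpha$ is constant. All elements of a small window at $z$ then fix this end, and hence commute. This contradicts $d(z)\geq1$.
\end{proof}

\subsection{The dimension of the field}

\begin{prop}\label{dim2}
Let $X$ be a non-empty perfect compact invariant set with dense peak points. The points where $P$ is a totally real plane are dense in the non-empty open subset $\{d\geq1\}$ of $X$.
\end{prop}

\begin{proof}
By Proposition \ref{start} and semicontinuity, it suffices to study an open subset of $X$ on which $d\geq1$ and $d^1$ are constant. Let $p$ be a peak point in it, and let $F$ be the Levi polynomial of the corresponding function. Then $F(p)=0$ and $\re F\leq-c|z-p|^2$ on $X$ near $p$. We exclude the other possibilities in turn.

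If $d=4$, Proposition \ref{viable} shows that $X$ has interior points, against Proposition \ref{interior}.

Suppose that $d=3$. The set $X$ contains curves through $p$ in all directions of $P(p)$. If $dF(p)=0$, the quadratic part of $F$ would have negative real part on a complex line of $P(p)$, which is absurd. So there are local coordinates $(x,y)$ at $p$ with $x=F$, and $P(p)=\{\re x=0\}$. Let $\varphi(s,y)$ be the largest value of $\re x$ among the points $(x,y)\in X$ near $p$ with $\im x=s$. By Proposition \ref{viable}, $\varphi$ is defined near $0$ and is lower semicontinuous. Since $X$ is closed, $\varphi$ is continuous. Moreover $\varphi(0)=0$ and $\varphi\leq-c|y|^2$. For small $x$, the open set $\{y:\varphi(\im x,y)>\re x\}$ is thus relatively compact, and its boundary gives points of $X$. By the maximum principle, these sets lie in $K$. They fill a non-empty open subset of $\C^2$, against Proposition \ref{interior}.

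Suppose that $P$ is a complex line at all points of $X$ near $p$. Take a deep field $Z$ with $|Z(p)|\geq r$, as in Proposition \ref{field}. For every $\vartheta\in\R$, the field $e^{i\vartheta}Z$ is at negligible distance from a continuous section of $P$ along $X$. By Proposition \ref{viable} and Gronwall's lemma, the holomorphic disc $t\mapsto\exp(tZ)p$, $|t|\leq r$, is at negligible distance from $X$. So $\re F\leq-cr^4/2$ on its boundary, while $F$ vanishes at its center. This contradicts the mean value property.

Finally, suppose that $d=1$. By Lemma \ref{iso}(1), some $A\in\fh(p)$ has a real eigenvalue $a\neq0$ on $P(p)$, and its other eigenvalue is $-a$. So $Av\notin P(p)$ whenever $v\notin P(p)$. By Lemma \ref{iso}(2), all limits of secants of $X$ at $p$ lie in $P(p)$. The same holds at nearby points. With Proposition \ref{viable}, this shows that $X$ is a $C^1$ curve near $p$. Any point of this curve can be transported to $p$, and then $e^{tA}$ contracts the tangent line as much as we wish. This contradicts Lemma \ref{contract}.
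\end{proof}

\subsection{Construction of the surface}
Assume that Theorem \ref{thmA} fails for $\Gamma$, and take $\nu$ and $Y$ from Lemma \ref{sweep}. By ergodicity, non-empty invariant open subsets of $Y$ have full measure and are dense. By Proposition \ref{dim2} and semicontinuity, $d\leq2$ on $Y$, and the invariant set
$$S=\{z\in Y:\ P(z)\text{ is a totally real plane}\}$$
is open and dense in $Y$. The argument of $\Omega|_P$ modulo $\pi$ is continuous and invariant on $S$, hence constant. After multiplying $\Omega$ by a constant, $\Omega|_P$ is real on $S$.

\begin{prop}\label{surface}
The set $S$ is a $C^1$ surface with tangent planes $P$, the action of $\Gamma$ on $S$ is minimal, and $Y\setminus S$ is countable.
\end{prop}

\begin{proof}
Let $z,z'\in S$ be close to $p\in S$. Put $s=|z'-z|$, and choose $\eps$ so that $r=s^{1/100}$ in Proposition \ref{field}. Take brackets of deep fields $Z_l=[Z'_l,Z''_l]$, for $l=1,2$, with $|Z_1\wedge Z_2|\geq r$ at $z$. The holomorphic functions $F_l=\Omega(Z_l',Z_l'')$ are real at $z$ and $z'$, up to negligible errors. Since the fields are divergence free up to such errors, $dF_l\approx\pm\Omega(Z_l,\cdot)$. By Taylor's formula,
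$$\im\Omega(Z_l(z),z'-z)=O(s^2/r)\qquad(l=1,2).$$
So $z'-z$ is within $O(s^2/r^2)=o(s)$ of $P(z)$. Hence $S$ is contained near $p$ in a Lipschitz graph over $P(p)$. By Proposition \ref{viable}, it is a full $C^1$ graph.

By the same proposition, the orbit closure of a point of $S$ contains its connected component. The orbit of a component is open and closed in $S$, and has full measure. So it is equal to $S$, and the action is minimal.

If $Y\setminus S$ were uncountable, its perfect kernel $X$ would be non-empty and invariant. Proposition \ref{dim2} would then give a point of $S$ in $\partial X\subset Y\setminus S$.
\end{proof}

By minimality and semicontinuity, $d^1$ is constant on $S$. By Lemma \ref{iso}(1), $\fh$ is a non-zero continuous invariant subbundle of $\mathfrak{sl}(P)$ over $S$.

\begin{prop}\label{full}
We have $\fh=\mathfrak{sl}(P)$ on $S$.
\end{prop}

\begin{proof}
Otherwise, $\fh$ or its orthogonal for the Killing form is an invariant line in $\mathfrak{sl}(P)$. By minimality, its type is constant on $S$.

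If it is elliptic, it defines together with $\Omega$ a continuous invariant Riemannian metric on $S$. By minimality, there is $\delta>0$ such that all closed balls of radius $\delta$ are compact, and all balls of radius $\delta/2$ have $\nu$-measure bounded below. So $S$ is compact. As $\Omega$ is real and nowhere zero on $S$, this contradicts Stokes' formula.

In the other cases, its eigenlines form an invariant field of one or two tangent lines. Let $\tilde S$ be the finite cover of $S$ consisting of these lines with an orientation, and fix a non-zero vector $e$ in one of them. Transports preserve these lines. Suppose that a composition of transports and elements of $\Gamma$ maps $e$ to $\lambda e$, with $0<\lambda\neq1$. Iterating it or its inverse, and preceding it by a transport, we contradict Lemma \ref{contract}.

So the images of $e$ under such compositions define a nowhere zero invariant vector field $V$ on a union $S'$ of components of $\tilde S$. The action on $S'$ is minimal, and preserves a finite measure $\nu'$ of full support which lifts $\nu$. In graph coordinates, $V$ solves a linear differential equation with continuous coefficients along every line, so it is $C^1$. Its flow $\varphi^t$ commutes with $\Gamma$. The largest $t_0\leq\infty$ such that the flow line of a point is defined on $(-t_0,t_0)$ is invariant and lower semicontinuous, hence constant. So the flow is complete.

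Let $I$ be a small open transversal. The map $(x,t)\mapsto\varphi^t(x)$ from $I\times\R$ to $S'$ is a local homeomorphism. It is injective on each strip $I\times[t,t+t_1]$, for some $t_1>0$. So $\nu'$ pulls back to a measure $\tilde\nu$ giving these strips bounded mass. The elements of $\Gamma$ lift to local maps
$$(x,t)\mapsto(f(x),t+\tau(x))$$
preserving $\tilde\nu$, and the maps $f$ form a minimal pseudogroup on $I$.

For $s>0$, project $e^{-s|t|}\tilde\nu$ to $I$, and normalize it on a fixed compact subinterval. Each $f$ changes this measure by a factor $e^{O(s)}$. By minimality, these measures are locally bounded. A limit as $s\to0$ is a non-zero invariant Radon measure on $I$. It has full support and no atoms, again by minimality. In the coordinate it defines, the elements of a small window act on $I$ by translations. Their commutators thus act by $(x,t)\mapsto(x,t+\tau(x))$, and commute with each other. Starting from two non-commuting elements, we obtain a non-trivial word of depth $2$ which fixes an open subset of $S$. This is impossible.
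\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We claim that $S$ is open in $K$. Otherwise there are points $z'_k\in K\setminus S$ converging to some $p\in S$. Let $z_k$ be a point of $S$ nearest to $z'_k$. The directions of $z'_k-z_k$ accumulate at a vector $v\notin P(p)$. By Proposition \ref{full}, $P(p)+\fh(p)v=\C^2$. By Lemma \ref{iso}(2), $d(z'_k)=4$ for some $k$. Then $d=4$ near $z'_k$, and $K$ has interior points by Proposition \ref{viable}. This contradicts Proposition \ref{interior}.

Consequently, the natural map $H^2_c(S,\C)\to\check H^2(Y,\C)$ factors through $\check H^2(K,\C)$. It is injective, because the countable compact set $Y\setminus S$ has $\check H^1=0$. Its source is non-zero, because $\Omega$ orients the surface $S$. But $\check H^2(K,\C)=0$ for every polynomially convex compact subset of $\C^2$, by Browder's theorem \cite[Section 2.3]{St}. This contradiction ends the proof.
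\end{proof}

\section{Stationary measures}\label{sec7}

For purely loxodromic $\mu$, Theorem \ref{thmB} follows from Theorem \ref{thmA} and \cite[Theorem 1.2]{N}. In general, we need the following substitute for the Green functions of \cite{N}.

\begin{lem}\label{escape}
Let $\mu$ be a finitely supported non-elementary probability measure on $G$. The probability that $f^n_\omega(z)\to\infty$ tends to $1$ as $\|z\|\to\infty$.
\end{lem}

\begin{proof}
Let $z_i\to\infty$, and take all limits along an ultrafilter. Put
$$v(g)=\lim_i\frac{\log\|g(z_i)\|}{\log\|z_i\|}.$$
Write $g=f^n_\omega$ in reduced form $a_{k+1}e_ka_k\cdots e_1a_1$. This expression describes the geodesic from the vertex $o=\mathrm{Aff}$ to $g^{-1}o$ in the Bass--Serre tree. The degrees of the $e_j$ are bounded by a constant $D$ depending only on $\mu$.

Call $e_j$ \textbf{bad} if $a_je_{j-1}\cdots a_1(z_i)$ converges to $I=[1:0:0]$. A bad factor divides $v$ by at most $D$. A factor which is not bad multiplies $v$ by at least $2$ and sends the sequence to $I$, so the next factor is not bad either. If $b$ is the number of bad factors, we get
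$$\log v(g)\geq(k-b)\log2-b\log D.$$
At an affine vertex, only one edge leads to a bad factor. At an elementary vertex, at most one outgoing edge can be followed by a bad factor: two such edges would give an element of $\mathrm{El}\setminus\mathrm{Aff}$ sending a sequence that does not converge to $I$ to another one. So, for all $g$, the first $2b-1$ edges of the geodesic lie on a single path, which depends only on $(z_i)$.

By Maher and Tiozzo \cite{MT} (see \cite[Section 2.3]{N}), $(f^n_\omega)^{-1}o$ converges to an end with non-atomic law, at positive linear speed. So $\mathbb Ek\geq cn$ for large $n$. Moreover, $\mathbb P(b\geq t)^2$ is at most the probability that the geodesics of two independent walks share $2t-1$ edges. This tends to $0$ as $t\to\infty$, uniformly in $n$ and in $(z_i)$. Since $b\leq k=O(n)$, we get $\mathbb Eb=o(n)$.

Hence there is $n$ such that $\mathbb E\log v(f^n_\omega)\geq2$ for every sequence $(z_i)$. It follows that
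$$\mathbb E\log\log\|f^n_\omega(z)\|\geq\log\log\|z\|+1$$
outside some ball. The increments of $\log\log\|\cdot\|$ are bounded there, and Azuma's inequality gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\nu$ be stationary. By Poincar\'e recurrence, the orbit of a $\nu$-typical point almost surely does not tend to infinity. By Lemma \ref{escape}, $\nu$ is compactly supported.

Consider a hyperbolic ergodic component of $\nu$. If one entire curve were the stable manifold of a point of its support for a set of itineraries of positive measure, then arbitrarily distant points would have bounded orbits with probability bounded below. This contradicts Lemma \ref{escape}. The same argument applies to the reversed walk. By Theorem \ref{roda}, all ergodic components of $\nu$ are therefore invariant. So $\nu$ is invariant under a non-elementary group, and Theorem \ref{thmA} applies.
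\end{proof}

\end{document}
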